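\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\B{{\mathbb B}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\id{{\mathbf 1}}
\def\var{{\rm var}}
\def\eps{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Gumbel fluctuations for internal diffusion limited\\
aggregation in dimension three or more}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Internal diffusion limited aggregation (internal DLA) builds a random subset
of $\Z^d$ by releasing random walks from the origin, each of which occupies
the first vacant site it meets. For $d\ge3$, the inner and outer radii of a
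cluster with the volume of a ball of radius $n$ are known to be within
$O(\sqrt{\log n})$ of $n$. We prove that both radii are asymptotically
deterministic: each differs from a non-random sequence by a quantity which
tends to zero in probability. For the inner error we find the limit law.
Its fluctuations are of order $1/\sqrt{\log n}$ and follow the Gumbel
distribution, and the depths of the deepest holes form a Poisson process.
We also compute the inner error up to $o(1)$, and an additive constant
appears in dimension three only. The proofs use a variance inequality
derived from the abelian property, and an interpolation which trades a
displacement of the source for a shift in time.
\end{abstract}

\section{Introduction}

Let $S_1,S_2,\dots$ be independent simple random walks started at the origin
of $\Z^d$. We call them explorers. Set $A(0)=\emptyset$, and obtain $A(k)$ by
adding to $A(k-1)$ the first site outside $A(k-1)$ visited by $S_k$. The
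$k$-th explorer is said to settle there, and $A(N)$ is the internal DLA
cluster of volume $N$. Write $\B_r=\{x\in\Z^d:\|x\|<r\}$, where $\|\cdot\|$
is the euclidean norm. The inner and outer errors are
\begin{equation}
\delta_I(n)=n-\min_{y\notin A(|\B_n|)}\|y\|,
\qquad
\delta_O(n)=\max_{x\in A(|\B_n|)}\|x\|-n .
\end{equation}
They measure the deepest hole and the longest tentacle of the cluster.

The model goes back to Meakin and Deutch~\cite{MD}, who wanted to know how
smooth a surface produced by diffusion can be, and to Diaconis and
Fulton~\cite{DF}. Lawler, Bramson and Griffeath~\cite{LBG} showed that both
errors are $o(n)$, and Lawler~\cite{L95} bounded them by $n^{1/3}$ up to
logarithms. For $d\ge3$, Asselah and Gaudilli\`ere~\cite{AG0} lowered the
exponent to $1/(d+1)$, and asked for the true size of the fluctuations.
Two series of papers, by the same authors~\cite{AG1,AG2} and by Jerison,
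Levine and Sheffield~\cite{JLS1,JLS2}, then brought the bound down to
$\log n$ in the plane and to $\sqrt{\log n}$ in higher dimensions. We use the
latter result in the form of \cite[Theorem~1]{JLS2}. Here $v_d$ is the volume
of the unit ball of $\R^d$.

\begin{theorem}[Jerison, Levine and Sheffield]\label{theo-JLS}
Assume $d\ge3$. For each $\gamma$ there is $C$ such that, for $r$ large enough,
\[
P\big(\B_{r-C\sqrt{\log r}}\subset A(\lfloor v_dr^d\rfloor)
\subset\B_{r+C\sqrt{\log r}}\big)\ge1-r^{-\gamma}.
\]
\end{theorem}

This order cannot be improved, since by~\cite{AG3} the inner error exceeds a
small multiple of $\sqrt{\log n}$ infinitely often. Spatial averages of the
fluctuations converge to a variant of the Gaussian free field~\cite{JLS3},
and we refer to~\cite{BSY} for a recent account of the subject. These results
do not say how random $\delta_I(n)$ and $\delta_O(n)$ are, or whether they
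have a limit law.

Our main result gives the limit law of the inner error. Let $g$ be the mean
number of visits to the origin of the simple random walk started there, and set
\begin{equation}
h_n=\sqrt{\frac{(d-1)g}{d}\log n},\qquad
\lambda_n=\frac{2d\,h_n}{g},\qquad
\beta_d=\begin{cases}\dfrac{3}{8\pi g}&\text{if }d=3,\\[2mm]
0&\text{if }d\ge4.\end{cases}
\end{equation}

\begin{theorem}\label{theo-inner}
Assume $d\ge3$. There is a deterministic sequence
\begin{equation}\label{centering}
m_I(n)=h_n+\beta_d+O\big((\log n)^{-1/6}\big)
\end{equation}
such that, for every real $x$,
\begin{equation}\label{gumbel}
\lim_{n\to\infty}P\Big(\lambda_n\big(\delta_I(n)-m_I(n)\big)\le x\Big)
=\exp(-e^{-x}).
\end{equation}
Moreover, the points $\lambda_n(n-\|y\|-m_I(n))$, for $y\notin A(|\B_n|)$,
converge in law to a Poisson process of intensity $e^{-x}dx$. In particular,
$\delta_I(n)-h_n$ tends to $\beta_d$ in probability.
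\end{theorem}

The number $m_I(n)$ is the depth beyond which one hole is expected. Our second
result is that the outer error is also deterministic, up to a vanishing
fraction of the lattice spacing.

\begin{theorem}\label{theo-outer}
Assume $d\ge3$. There is a deterministic sequence $m_O(n)$, which lies between
two positive multiples of $\sqrt{\log n}$, such that
\[
\lim_{n\to\infty}P\Big(|\delta_O(n)-m_O(n)|\le(\log n)^{-1/500}\Big)=1 .
\]
\end{theorem}

We do not obtain a limit law for the outer error, and the exponent $1/500$ is
a product of the proof. Note also that the error term in \eqref{centering} is
larger than $1/\lambda_n$, so that we cannot substitute $h_n+\beta_d$ for
$m_I(n)$ in \eqref{gumbel}.

Let us explain the picture behind Theorem~\ref{theo-inner}. We measure time by
the radius of the cluster. An isolated hole at depth $h$ is hit at rate close
to $2dh/g$, so a site is still vacant at this depth with probability about
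$\exp(-dh^2/g)$. There are of order $n^{d-1}$ candidates, whence the value of
$h_n$. In dimension three, the front near a hole lags by a distance of order
one, and the front is close enough to affect the hitting rate at the same
order. These two effects produce $\beta_3$. The last holes are then filled
almost independently, at rate $\lambda_n$. Thus the coupon-collector mechanism,
which was built into the flashing process of~\cite{AG0}, governs the deepest
holes of internal DLA itself. Belius~\cite{Be1,Be2} obtained Gumbel laws for
cover times by stopping slightly early and covering a sparse set, and we
follow this plan. Three new estimates make it work here.
\begin{itemize}
\item {\it A variance inequality.} By the abelian property, the influence of
any explorer can be measured by releasing it last. It is then a harmonic
function, to which Harnack's inequality applies. This shows that the number of
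deep holes is concentrated as soon as its mean exceeds a power of $\log n$.
The abelian property is also combined with a variance bound, that of Efron and
Stein, in~\cite{BSY}.
\item {\it The probability of one hole.} The upper bound comes from a
multiplicative form of the identity of~\cite{LBG}, in the spirit of the
exponential estimates of~\cite{AG2,AG3}. For the lower bound, we tilt the
walks and compute an entropy, as is done for disconnection events
in~\cite{LS}.
\item {\it Moving the source.} The cluster has no translation invariance, and
lattice effects could matter on the scale $1/\lambda_n$. We show that moving
the source by one step has, locally, the effect of a shift in time. Hence the
probability that a site is occupied depends essentially on its depth and its
direction only.
\end{itemize}
For Theorem~\ref{theo-outer} we do not compute the probability of a tentacle.
We prove instead that this probability increases very fast with time. The
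reason is that a tentacle needs many explorers, and that each of them reaches
it much more easily once the front has advanced.

Section~\ref{sec-notation} sets the notation and gathers the classical tools.
Section~\ref{sec-variance} contains the variance inequality. In
Section~\ref{sec-harmonic} we estimate the harmonic measure of a typical
cluster, and we move the source. Theorem~\ref{theo-inner} is proved in
Section~\ref{sec-inner} and Theorem~\ref{theo-outer} in
Section~\ref{sec-outer}. The lower bound on the probability of a hole is in
the Appendix.

\section{Notation and useful tools}\label{sec-notation}

\subsection{Notation}

From now on $d\ge3$, $n$ is large, and $c,C$ are positive constants which do
not depend on $n$. We write $\B(x,r)=x+\B_r$, and $\partial A$ for the set of
sites outside $A$ with a neighbor in $A$. Under $\P_z$, $S$ is a simple random
walk started at $z$, independent of the cluster. Its transition operator is
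$\Pi$, and $\Delta=\Pi-I$. We denote by $\tau_A$ its first time outside $A$,
by $G_A$ the Green's function of the walk killed at $\tau_A$, and by
\[
\omega_A(x)=\P_0\big(S(\tau_A)=x\big)
\]
the harmonic measure. We set $G=G_{\Z^d}$ and $G_r=G_{\B_r}$, so that $g=G(0,0)$.

\paragraph{Continuous time.}
We let the explorers arrive at the origin according to a Poisson process of
rate $\rho_t=dv_dt^{d-1}$, and each performs its whole walk upon arrival. The
mean number of arrivals up to time $t$ is $N_t=v_dt^d$. The cluster at time $t$
is $A_t$, and the {\it depth} of $y$ at time $t$ is $t-\|y\|$. When explorers
are killed as they leave a set $D$, the cluster is denoted $A^D_t$.

\paragraph{The abelian property.}
Attach to each site a sequence of independent jumps, to be used by the
successive departures from this site. The final cluster and the number of
jumps along each oriented edge do not depend on the order in which explorers
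are introduced and moved~\cite{DF}. They increase when explorers or occupied
sites are added. Thus we may stop some explorers and release them later, and
$A^D_t$ is increasing in $t$ and in $D$. This holds for any Markov chain in
place of $S$.

\paragraph{Scales.}
We fix a large constant $\kappa$, and set
\begin{equation}
K=\kappa\sqrt{\log n}\ \ge 2h_n,\qquad w=K^{0.99},\qquad
L=\log^3n,\qquad \eta=\log^{-5}n .
\end{equation}
An event is {\it overwhelming} if its complement has probability
$O(n^{-200d})$. With such an exponent, exceptional events remain negligible
after multiplication by the few powers of $n$ which occur below. By
Theorem~\ref{theo-JLS} and the concentration of Poisson variables, the event
\begin{equation}\label{apriori}
\B_{t-K/2}\subset A_t\subset\B_{t+K/2}\quad\text{for all }t\in[n/8,3n]
\end{equation}
is overwhelming when $\kappa$ is large.

\subsection{Some useful tools}

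The following facts are classical; see \cite[Chapters 4--6]{LL} and
\cite[Section~2]{JLS2}. With $a=2/((d-2)v_d)$,
\begin{equation}\label{green}
G(0,x)=a\|x\|^{2-d}+O(\|x\|^{-d}).
\end{equation}
The remainder has Laplacian $O(\|x\|^{-d-2})$. By the interior gradient
estimate, its increments between neighbors are therefore $O(\|x\|^{-d-1})$.
Also, $G(0,x)\le g-1$ for $x\ne0$. For $x\in\B_r$, let $\ell_r(x)=r-\|x\|+1$.
Then $G_r(0,x)$ is of order $\ell_r(x)r^{1-d}$ when $\|x\|\ge r/2$, and
\begin{equation}\label{green-center}
G_r(0,x)=\frac{2}{v_d}\big(\ell_r(x)+O(1)\big)r^{1-d}
\qquad\text{if }\ell_r(x)\le\sqrt r .
\end{equation}
For $x,y\in\B_r$,
\begin{equation}\label{green-ball}
G_r(x,y)\le\frac{C}{(1+\|x-y\|)^{d-2}}
\Big(1\wedge\frac{\ell_r(x)}{\|x-y\|}\Big)
\Big(1\wedge\frac{\ell_r(y)}{\|x-y\|}\Big).
\end{equation}
Summing this bound, we have for $j\ge1$
\begin{equation}\label{green-sums}
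\sum_xG_r(x,y)^2\le C\ell_r(y),\qquad
\sum_{x:\ j\le\ell_r(x)<j+1}G_r(x,y)\le C\big(j\wedge\ell_r(y)\big).
\end{equation}
A nonnegative function $\Psi$ which is harmonic in $\B_r$ satisfies
\begin{equation}\label{harnack}
\Psi(z)\le C\big(r/\ell_r(z)\big)^{d-1}\Psi(0),\qquad z\in\B_r .
\end{equation}
Finally, let $r$ be of order $n$. A walk started within distance $O(K)$ of
$\partial\B_r$ travels a distance $R$ before leaving $\B_r$ with probability
$O(K/R)$. It travels a distance $L/4$ while staying within distance $O(K)$ of
$\partial\B_r$ with probability at most $e^{-cL/K}$, which is smaller than any
power of $n$. We call the latter bound the {\it confinement estimate}.

We need to count lattice points in very thin shells.

\begin{lemma}\label{lem-lattice}
Let $Q\subset\Z^d$ be a product of intervals, let $\hat Q$ be the union of the
unit cubes centered on $Q$, and let $\sigma(Q)$ be the area of the part of the
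sphere of radius $n$ which lies in $\hat Q$. For $n-2K\le r_1<r_2\le n+2K$,
\[
\big|Q\cap(\B_{r_2}\setminus\B_{r_1})\big|=\sigma(Q)(r_2-r_1)+O(n^{d-4/3}).
\]
Also, $|\B_n|=N_n+O(n^{d-4/3})$.
\end{lemma}

\begin{proof}
Van der Corput's estimate~\cite{Kr} states that the sum of
$\{\sqrt{R^2-j^2}\}-\frac12$ over the integers $j$ of any subinterval of
$[-R/\sqrt2,R/\sqrt2]$ is $O(R^{2/3})$, for $R\ge1$. Here $\{\cdot\}$ is the
fractional part. Hence, for $r\le2n$, the number of sites in each
two-dimensional coordinate slice of $Q\cap\B_r$ differs by $O(n^{2/3})$ from
the area of the same slice of $\hat Q\cap\{\|x\|<r\}$. As a function of any of
the other $d-2$ coordinates, this area has a derivative of total variation
$O(n)$. The sum of the areas is thus the volume up to $O(n^{d-2})$, and
\[
|Q\cap\B_r|={\rm Vol}\big(\hat Q\cap\{\|x\|<r\}\big)+O(n^{d-4/3}).
\]
It remains to note that the derivative of this volume in $r$ is
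$\sigma(Q)+O(Kn^{d-2})$ when $|r-n|\le2K$.
\end{proof}

The number of arrivals up to time $n$ fluctuates by $n^{d/2}\le n^{d-3/2}$.
So, with probability tending to one,
\begin{equation}\label{depoisson}
A_{n-n^{-1/4}}\subset A(|\B_n|)\subset A_{n+n^{-1/4}} .
\end{equation}

As in the analysis of the divisible sandpile~\cite{LP}, we use the function
\[
u_t(x)=N_t\big(G(0,x)-at^{2-d}\big)+\|x\|^2-t^2,
\qquad\text{for which}\quad\Delta u_t=1-N_t\id_0 .
\]
If $G$ is replaced by its principal part in \eqref{green}, we get a radial
function which vanishes with its derivative at radius $t$, and whose second
derivative at radius $r$ is $2+2(d-1)(t/r)^d$. It follows that
\begin{equation}\label{u}
u_t(x)\ge c(t-\|x\|)^2-C,\qquad\text{and}\qquad
u_t(x)=d(t-\|x\|)^2+O(1)\ \text{ if }\big|t-\|x\|\big|\le t^{1/3}.
\end{equation}
Since $u_t=O(1)$ on $\partial\B_t$, we have for $y\in\B_t$
\begin{equation}\label{mu}
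\mu_t(y):=N_tG_t(0,y)-\sum_{x\in\B_t}G_t(x,y)
=u_t(y)-\E_y\big[u_t(S(\tau_{\B_t}))\big]=u_t(y)+O(1).
\end{equation}

The next lemma rests on the observation of~\cite{LBG} that explorers which are
continued after settling are independent walks.

\begin{lemma}\label{lem-product}
Let $\Sigma\subset D$ be finite sets, and let $f\ge-1$ be harmonic in
$D\setminus\Sigma$ and zero outside $D$. Kill the explorers when they leave
$D\setminus\Sigma$, and let $Z(z)$ be the number killed at $z\in\Sigma$ up to
time $t$. Then
\begin{equation}\label{product}
E\Big[\prod_{z\in\Sigma}(1+f(z))^{Z(z)}
\prod_{x\in A_t^{D\setminus\Sigma}}(1+f(x))\Big]=e^{N_tf(0)} .
\end{equation}
In particular, let $\Sigma\subset\B_t$ and $\theta>0$ be such that
$\varphi=\theta\sum_{y\in\Sigma}G_t(\cdot,y)$ is at most $1$ on $\Sigma$, and
at most $1-1/(2g)$ elsewhere. Then
\begin{equation}\label{vacant}
\begin{split}
\log P\big(A_t^{\B_t}\cap\Sigma=\emptyset\big)
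&\le-N_t\varphi(0)-\sum_{x\in\B_t\setminus\Sigma}\log(1-\varphi(x))\\
&\le-\theta\sum_{y\in\Sigma}\mu_t(y)+C\sum_x\varphi(x)^2 .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Continue each settled explorer until it leaves $D\setminus\Sigma$, and take
the product of $1+f$ over the final positions of all explorers. We have a
Poisson number of independent walks, so the mean of this product is
$e^{N_tf(0)}$. Averaging first over the continuations gives \eqref{product}.
For \eqref{vacant}, take $D=\B_t$ and $f=-\varphi$, restrict the expectation
to the event that no explorer reaches $\Sigma$, and bound the product from
below by the product over all of $\B_t\setminus\Sigma$.
\end{proof}

\section{A variance inequality}\label{sec-variance}

In the next proposition the explorers may follow any Markov chain $S$, killed
when it leaves a finite set $D$, and $A_s$ stands for $A^D_s$. Give a real
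weight to each oriented edge, and let the weight of a path be the sum of the
weights of its jumps. For $A\subset D$, let $X_A$ be the weight of $S$ up to
time $\tau_A$, and let $\psi_A(z)=\E_z[X_A]$.

\begin{proposition}\label{prop-variance}
The total weight $F$ of the paths of the explorers which arrive up to time $t$
satisfies
\begin{equation}\label{variance}
\var(F)\le E\int_0^t\rho_s\,
\E_0\Big[\Big(X_{A_s}+\psi_{A_t}\big(S(\tau_{A_s})\big)\Big)^2\Big]ds .
\end{equation}
\end{proposition}

\begin{proof}
Let $V_s(A)$ be the mean weight of the explorers arriving in $(s,t]$, given
that $A_s=A$. The conditional expectation of $F$ given the past at time $s$ is
the weight accumulated so far, plus $V_s(A_s)$. This martingale has bounded
variation, so $\var(F)$ is the expected sum of the squares of its jumps.

Suppose an explorer arrives at time $s$, finds the cluster $A$, and settles at
$z$. The jump is the weight of its path, plus $V_s(A\cup\{z\})-V_s(A)$. Adding
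$z$ to $A$ amounts to introducing an explorer at $z$. By the abelian property,
we may introduce it after all those arriving in $(s,t]$. Therefore
\[
V_s(A\cup\{z\})-V_s(A)=E\big[\psi_{A_t}(z)\,\big|\,A_s=A\big].
\]
If the explorer is killed at $z\notin D$, the jump is the weight of its path,
and $\psi_{A_t}(z)=0$. Jensen's inequality now gives \eqref{variance}.
\end{proof}

We return to the simple random walk.

\begin{corollary}\label{cor-variance}
Let $|t-n|\le1$, let $D\supset\B_t$ be finite, and let
$\Gamma\subset\Z^d\setminus\{0\}$. Let $F$ be the number of explorers of the
process $A^D$ which settle or are killed in $\Gamma$ up to time $t$, and let
$Y=\rho_t\,\omega_{A^D_t}(\Gamma)$. For $5K\le T\le n/2$,
\begin{equation}\label{variance2}
\var(F)\le C\,E\big[TY+T^{2-d}Y^2\big]+o(1).
\end{equation}
\end{corollary}

\begin{proof}
Apply \eqref{vacant} with $\Sigma=\{y\}$ and $\theta=1/g$. By
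\eqref{green-sums}, \eqref{u} and \eqref{mu}, we have for all $t\ge n/8$ and
$y\in\B_t$
\begin{equation}\label{onehole}
P\big(y\notin A_t^{\B_t}\big)\le\exp\big(-c\,\ell_t(y)^2+C\ell_t(y)\big),
\end{equation}
with constants depending on $d$ only. For $\kappa$ large, the event that
\eqref{apriori} holds and that $\B_{t-K}\subset A^D_t$ is thus overwhelming.
We work on this event, since its complement contributes $o(1)$ to
\eqref{variance}.

Give the edge from $x$ to $x'$ the weight $\id_\Gamma(x')-\id_\Gamma(x)$, and
let $\Psi(z)=\P_z(S(\tau_{A^D_t})\in\Gamma)$. The expression squared in
\eqref{variance} is $\Psi(z_s)$, where $z_s=S(\tau_{A^D_s})$. Moreover
$\E_0[\Psi(z_s)]=\Psi(0)=Y/\rho_t$. For $s\ge t-T$ we use $\Psi^2\le\Psi$, and
obtain a contribution at most $TY$. For $s<t-T$ we have
$\ell_{t-K}(z_s)\ge(t-s)/3$. As $\Psi$ is harmonic in $\B_{t-K}$,
\eqref{harnack} gives $\Psi(z_s)\le CY(t-s)^{1-d}$. These times contribute at
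most
\[
CY^2\int_0^{t-T}(t-s)^{1-d}\,ds\le CT^{2-d}Y^2 .\qedhere
\]
\end{proof}

\section{Estimates on the harmonic measure}\label{sec-harmonic}

\subsection{Regular clusters}

The bound \eqref{apriori} locates the front up to $K$, which is the order of
the holes and tentacles we study. We show that, as far as a random walk can
tell, the front is located up to $w=o(K)$. We call {\it deep holes} of $A$ at
time $t$ the sites of $\B_{t-K^{0.94}}\setminus A$. We say that $A$ is
{\it $t$-regular} if the following hold.
\begin{itemize}
\item[(R1)] $\B_{t-K}\subset A\subset\B_{t+K}$.
\item[(R2)] Every ball $\B(x,L)$ contains fewer than $K^{0.4}$ deep holes.
\item[(R3)] $G_A(0,b)\le n^{1-d}\exp(-K^{0.009})$ whenever $\|b\|\ge t+w$.
\end{itemize}
If $\B_{t-K}\subset A$ and (R2) holds, then for $\|b\|\ge t-K$
\begin{equation}\label{holesum}
\sum_{x\text{ deep hole}}G_{t+2K}(b,x)\le CK^{0.4},\qquad
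\sum_{\substack{x\text{ deep hole}\\ \|x-b\|\ge\sqrt K}}G_{t+2K}(b,x)\le CK^{-0.1}.
\end{equation}
This is clear for the holes in $\B(b,L)$. Those at distance between $jL$ and
$(j+1)L$ from $b$ are covered by $O(j^{d-2})$ balls of radius $L$, and by
\eqref{green-ball} each of them contributes $O(K^2(jL)^{-d})$.

\begin{proposition}\label{prop-regular}
For any $D\subset\Z^d$, with overwhelming probability, $A^D_t$ is $t$-regular
for all $t\in[n/4,2n]$ such that $\B_t\subset D$.
\end{proposition}

\begin{proof}
We have $A_t^{\B_t}\subset A_t^D\subset A_t$. It is thus enough to prove the
first inclusion of (R1) and (R2) for $A_t^{\B_t}$, and the rest for $A_t$. We
may also fix an integer $t$, by monotonicity in time, since the bounds below
tolerate a change of the radii by one and a union bound over $t$. Property
(R1) follows from \eqref{onehole} and \eqref{apriori}.

\step{Step 1: deep holes are few.}
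Let $k=\lceil K^{0.4}\rceil$, and let $\Sigma$ consist of $k$ sites with depths
between $K^{0.94}$ and $K$. Since $\sum_{y\in\Sigma}G(\cdot,y)\le Ck^{2/3}$, we
can use \eqref{vacant} with $\theta=ck^{-2/3}$. With \eqref{green-sums}, we get
\[
\log P\big(A_t^{\B_t}\cap\Sigma=\emptyset\big)
\le-ck^{1/3}K^{1.88}+Ck^{2/3}K\le-K^{2.01}.
\]
At most $Cn^d(CL^d)^k=\exp(O(K^2))$ such sets lie in a ball of radius $L$.
This proves (R2).

\step{Step 2: the cluster is sparse above the front.}
Let $q=K^{0.98}$, fix $\eps>0$, and let $\Sigma=\B(b,q)$ with
$t+q\le\|b\|\le t+K$. We show that, with overwhelming probability,
\begin{equation}\label{sparse}
|A_t\cap\B(b,q)|\le\eps q^d\quad\text{for all such }b .
\end{equation}
Let $D'=\B_{t+2K}$ and $A^\circ=A_t^{D'\setminus\Sigma}$, and let $Z$ be the
number of explorers killed in $\Sigma$. Releasing them shows that
$|A_t^{D'}\cap\Sigma|\le Z$, and $A_t^{D'}=A_t$ on \eqref{apriori}.

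Let $\varphi(x)$ be the probability, starting from $x$, to hit $\Sigma$ before
leaving $D'$. It is the $G_{D'}$-potential of a measure on $\Sigma$ of mass
$O(q^{d-2})$. By \eqref{green-ball},
$\varphi(x)\le1\wedge C(K/\|x-b\|)^{d-1}$, so that $\sum\varphi^2\le CK^d$.
The Laplacian of $u_t\id_{\B_t}$ is $\id_{\B_t}-N_t\id_0$, up to a bounded
error supported within distance one of the sphere of radius $t$. Applying
$G_{D'}$ and using \eqref{green-sums}, we obtain for $z\in\Sigma$
\[
N_tG_{D'}(0,z)-\sum_{x\in\B_t}G_{D'}(x,z)=O(K).
\]
Let $\mathcal E$ be the event that $A_t^{\B_t}$ contains $\B_{t-K}$ and
satisfies (R2). Note that $A_t^{\B_t}\subset A^\circ$. On $\mathcal E$, we
bound the contribution of the sites of $\B_t\setminus A^\circ$ by
\eqref{holesum} if they are deep holes, and by \eqref{green-sums} otherwise:
\[
N_t\varphi(0)-\sum_{x\in A^\circ}\varphi(x)
\le Cq^{d-2}\big(K+K^{0.4}+K^{1.94}\big)=o(q^d).
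\]
We use \eqref{product} with $f=\alpha\varphi$ and $\alpha=K^{-1/2}(q/K)^d$.
Since $\alpha\sum\varphi^2=o(q^d)$, it yields
\[
E\big[(1+\alpha)^Z\id_{\mathcal E}\big]\le\exp\big(o(\alpha q^d)\big).
\]
As $\alpha q^d=K^{0.96d-0.5}\ge K^{2.38}$, Markov's inequality and a union
bound over $b$ give \eqref{sparse}.

\step{Step 3: proof of (R3).}
Under \eqref{sparse}, a walk started at $b$ spends a mean time at most
$C\eps^{2/d}q^2$ in $A_t\cap\B(b,q)$. With probability at least $3/4$, it needs
more than $cq^2$ steps to leave $\B(b,q)$. For $\eps$ small, it therefore
leaves $A_t$ before leaving $\B(b,q)$ with probability at least $1/2$. Since
$G_{A_t}(0,\cdot)$ is harmonic in $A_t\setminus\{0\}$ and vanishes outside $A_t$,
\[
G_{A_t}(0,b)\le\frac12\max_{b'\in\partial\B(b,q)}G_{A_t}(0,b')
\qquad\text{for }\|b\|\ge t+q .
\]
If $\|b\|\ge t+w$, we iterate this $\lfloor w/2q\rfloor=\lfloor K^{0.01}/2\rfloor$
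times. We conclude with the bound $G_{A_t}(0,\cdot)\le CKn^{1-d}$, valid
outside $\B_t$.
\end{proof}

\begin{lemma}\label{lem-rate}
Let $t\in[n/4,2n]$, and let $A$ be $t$-regular.
\begin{itemize}
\item[(i)] We have $\rho_t\,\omega_A(y)\le CK$ for all $y$. If $y\notin A$ has
depth $h\ge2w$, and is the only vacant site of $\B(y,\sqrt K)$, then
\[
\rho_t\,\omega_A(y)=\frac{2dh}{g}+O(w).
\]
\item[(ii)] For any site $x$, there is $r\in[t-3w,t-2w]$ such that
$G_A(0,b)\ge n^{1-d}$ for all $b\in\B_r\setminus\B_{r-1}$ with $\|b-x\|\le L/2$.
\end{itemize}
\end{lemma}

\begin{proof}
The first bound of (i) follows from (R1) and \eqref{green-center}. The
Laplacian of $G_A(0,\cdot)$ is $\omega_A-\id_0$. Hence, for any $R$ and
$b\in\B_R$,
\begin{equation}\label{representation}
G_A(0,b)=G_R(0,b)-\sum_{z\in\B_R\setminus A}G_R(b,z)\,\omega_A(z)
+\E_b\big[G_A(0,S(\tau_{\B_R}))\big].
\end{equation}
For $b=y$ the left-hand side is zero. We take $R=t-w$ and use \eqref{holesum},
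and then take $R=t+w$ and use (R3). This gives
\[
\frac{G_{t-w}(0,y)-CK^{0.9}n^{1-d}}{G_{t-w}(y,y)}\le\omega_A(y)
\le\frac{G_{t+w}(0,y)+n^{1-d}}{G_{t+w}(y,y)} .
\]
Both denominators are $g+O(1/w)$, and (i) follows from \eqref{green-center}.

Fewer than $K^{0.4}$ deep holes lie in $\B(x,L)$, and $K^{0.9}=o(w)$. We can
thus choose $r\in[t-3w,t-2w]$ at distance more than $\sqrt K+1$ from all their
norms. For $b$ as in (ii), \eqref{representation} with $R=t-w$ and
\eqref{holesum} give $G_A(0,b)\ge(cw-CK^{0.9})n^{1-d}$.
\end{proof}

\subsection{Moving the source}

\begin{proposition}\label{prop-move}
Let $x,x'$ be sites with norms in $[0.9n,1.1n]$, whose coordinates differ by
at most $\eta n$. For $|s|\le2K$,
\[
P\big(x'\in A_{\|x'\|+s+1/\log n}\big)\ge P\big(x\in A_{\|x\|+s}\big)-n^{-10d}.
\]
\end{proposition}

\begin{proof}
We prove that, for a unit vector $e\in\Z^d$, $\|x\|\in[0.8n,1.2n]$ and
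$|s|\le2K+1$,
\begin{equation}\label{onestep}
P\big(x-e\in A_{\|x-e\|+s+CKL/n}\big)\ge P\big(x\in A_{\|x\|+s}\big)-n^{-100d}.
\end{equation}
The proposition follows by iterating along a path of at most $d\eta n$ steps,
since $KL\eta=o(1/\log n)$.

\step{Step 1: interpolation.}
With a large constant $C_0$, set
\[
t=\|x\|+s,\qquad t'=t-\frac{e\cdot x}{\|x\|}+C_0\frac{KL}{n},\qquad
\xi=d\,\frac{e\cdot x}{\|x\|^2}.
\]
Then $t'\le\|x-e\|+s+CKL/n$. For $\alpha\in[0,1]$, launch independent Poisson
numbers of explorers from $0$ and from $e$, with means $(1-\alpha)N_t$ and
$\alpha N_{t'}$, and kill them outside $\B_{t+3K}$. Let $A$ be the cluster, and
$p(\alpha)=P(x\in A)$. By translation $p(1)\le P(x-e\in A_{t'})$, and by
\eqref{apriori} $p(0)\ge P(x\in A_t)-O(n^{-200d})$. Differentiating a Poisson
law adds one explorer, which we release last. Thus
\begin{equation}\label{derivative}
p'(\alpha)=E\big[N_{t'}\Psi(e)-N_t\Psi(0)\big],
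\qquad\text{where}\quad\Psi(z)=\P_z\big(S(\tau_A)=x\big).
\end{equation}

The event $\B_{t-K}\subset A$ is overwhelming. Indeed, one of the sources has
mean at least $N_t/3$, and by \eqref{onehole} its explorers alone cover
$\B_{t/2}$. For $\|y\|\ge t/2$ we have $G_t(e,y)=(1+O(1/n))G_t(0,y)$.
Lemma~\ref{lem-product} holds for two sources, with $N_tf(0)$ replaced by
$(1-\alpha)N_tf(0)+\alpha N_{t'}f(e)$, and this changes the exponent in
\eqref{onehole} by $O(\ell_t(y))$ only. We now fix $A$ with
$\B_{t-K}\subset A\subset\B_{t+3K}$.

\step{Step 2: comparing Green's functions.}
Let $z$ be such that $\zeta=\|z\|-\|x\|$ is $O(K)$. By \eqref{green} and the
bound on the increments of its remainder,
\[
f(z):=G(e,z)-(1+\xi)G(0,z)
=a\big(\|z-e\|^{2-d}-(1+\xi)\|z\|^{2-d}\big)+O(n^{-d-1}).
\]
We expand in $e$. The second order term is homogeneous of degree $-d$ in $z$,
so it differs from its value at $x$ by $O(\|z-x\|n^{-d-1})$. What remains is
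$a\big((d-2)(e\cdot z)\|z\|^{-d}-\xi\|z\|^{2-d}\big)$. We expand the powers of
$\|z\|$ around $\|x\|$. By the choice of $\xi$, this expression is an affine
function of $z$, plus
\[
a\,d(d-2)\,\zeta\,\frac{e\cdot(x-z)}{\|x\|^{d+1}}+O(K^2n^{-d-1}).
\]
Thus $f(z)$ is an affine function of $z$ up to $O(K(K+\|z-x\|)n^{-d-1})$.

Let $b\in\B_{t-K}\setminus\B_{t-K-1}$ with $\|b-x\|\le L$. Since
$\P_b(\|S(\tau_A)-b\|>R)\le CK/R$, we have
$\E_b\|S(\tau_A)-x\|\le L+CK\log n\le CL$. Affine functions are harmonic, so
\[
G_A(e,b)-(1+\xi)G_A(0,b)=f(b)-\E_b\big[f(S(\tau_A))\big]=O(KLn^{-d-1}).
\]
As $G_A(0,b)\ge G_{t-K}(0,b)\ge cn^{1-d}$, we obtain
\begin{equation}\label{ratio}
G_A(e,b)\ge\big(1+\xi-CKLn^{-2}\big)G_A(0,b).
\end{equation}

\step{Step 3: conclusion.}
Decompose according to the last visit to $\B_{t-K}$. For $z\in\{0,e\}$ this
gives $\Psi(z)=\sum_bG_A(z,b)k(b)$. The sum is over
$b\in\B_{t-K}\setminus\B_{t-K-1}$, and $k(b)$ is the probability, starting
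from $b$, to leave $A$ at $x$ without returning to $\B_{t-K}$. By the
confinement estimate, the terms with $\|b-x\|>L$ add up to $O(n^{-200d})$.
Hence, by \eqref{ratio},
\[
\Psi(e)\ge\big(1+\xi-CKLn^{-2}\big)\Psi(0)-O(n^{-200d}).
\]
On the other hand, $N_{t'}/N_t\ge1-\xi+C_0KLn^{-2}$. For $C_0$ large,
\eqref{derivative} gives $p'(\alpha)\ge-n^{-150d}$, and \eqref{onestep} follows.
\end{proof}

\section{The inner ball}\label{sec-inner}

In this section $|t-n|\le1$, and we write $\lambda=\lambda_n$. Both $h_n$ and
$\lambda$ are of order $K$, and $\exp(dh_n^2/g)=n^{d-1}$.

\subsection{The probability of a hole}

\begin{proposition}\label{prop-hole}
If $y$ has depth $h\in[h_n/2,K]$ at time $t$, then
\[
\log P(y\notin A_t)\le-\frac dg(h-\beta_d)^2+O(K^{2/3}).
\]
Equality holds when $h\le2h_n$.
\end{proposition}

\begin{proof}
Let $\varphi=G_t(\cdot,y)/G_t(y,y)$. This is the probability to hit $y$ before
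leaving $\B_t$, and it is at most $1-1/g$ outside $y$. Set
\begin{equation}\label{def-I}
I=N_t\varphi(0)+\sum_{x\in\B_t\setminus\{y\}}\log(1-\varphi(x)).
\end{equation}
By \eqref{vacant}, $P(y\notin A_t)\le e^{-I}$. Proposition~\ref{prop-lower} of
the Appendix gives $P(y\notin A_t)\ge\exp(-I-CK^{2/3})$ when $h\le2h_n$. It
remains to compute $I$. By \eqref{green-ball}, $\sum\varphi^3=O(\log h)$. With
\eqref{u} and \eqref{mu}, this gives
\begin{equation}\label{I-expansion}
I=\frac{dh^2}{G_t(y,y)}-\frac{1}{2G_t(y,y)^2}\sum_xG_t(x,y)^2+O(\log h).
\end{equation}
If $d\ge4$, the sum is $O(\log h)$ and $G_t(y,y)=g+O(h^{-2})$. Thus
$I=dh^2/g+O(\log h)$.

Assume $d=3$, so that $a=3/(2\pi)$. Let $y^*$ be a site closest to
$t^2y/\|y\|^2$. For $z\in\partial\B_t$ we have
$\|z-y^*\|=(1+O(h/n))\|z-y\|+O(1)$, and hence $G(z,y)-G(z,y^*)=O(h^{-2})$. By
the maximum principle,
\[
G_t(x,y)=G(x,y)-G(x,y^*)+O(h^{-2}),\qquad x\in\B_t .
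\]
In particular $G_t(y,y)=g-a/(2h)+O(h^{-2})$. By \eqref{green-ball}, the sites
with $\|x-y\|>h^{3/2}$ contribute $O(\sqrt h)$ to the sum in
\eqref{I-expansion}. On the other sites we replace $G_t(x,y)$ by
$a/\|x-y\|-a/\|x-y^*\|$, and the sum by an integral over a half-space, again
with an error $O(\sqrt h)$. Therefore
\[
\sum_xG_t(x,y)^2=\frac{a^2}{2}\int_{\R^3}
\Big(\frac1{\|x-y\|}-\frac1{\|x-y^*\|}\Big)^2dx+O(\sqrt h)
=4\pi a^2h+O(\sqrt h),
\]
since the integral equals $4\pi\|y-y^*\|$ by Plancherel's formula. Finally,
\[
I=\frac{3h^2}{g}+\frac{3ah}{2g^2}-\frac{3ah}{g^2}+O(\sqrt h)
=\frac3g\Big(h-\frac{a}{4g}\Big)^2+O(\sqrt h),
\]
and $a/(4g)=\beta_3$.
\end{proof}

We say that a vacant site $y$ is {\it isolated} if it is the only vacant site
of $\B(y,\sqrt K)$.

\begin{lemma}\label{lem-hazard}
If $y$ has depth $h$ at time $t$, with $|h-h_n|\le2$, then
\begin{equation}\label{pair}
P\big(y\notin A_t,\ y\text{ is not isolated}\big)\le n^{1-d-c},
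\end{equation}
and
\begin{equation}\label{hazard}
-\frac{d}{dt}\log P(y\notin A_t)=\lambda+O(w).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\ne y$ belong to $\B(y,\sqrt K)$. Since $G\le g-1$ off the diagonal, we
can apply \eqref{vacant} with $\Sigma=\{x,y\}$ and $\theta=1/(2g-1)$. We get
\[
\log P(x\notin A_t,\ y\notin A_t)\le-\frac{2dh_n^2}{2g-1}(1+o(1))
=-\frac{2g+o(1)}{2g-1}\,(d-1)\log n .
\]
Summing over $x$ gives \eqref{pair}. The left-hand side of \eqref{hazard} is
$E[\rho_t\,\omega_{A_t}(y)\,|\,y\notin A_t]$, and
$P(y\notin A_t)=n^{1-d+o(1)}$ by Proposition~\ref{prop-hole}. So
\eqref{hazard} follows from \eqref{pair}, Proposition~\ref{prop-regular} and
Lemma~\ref{lem-rate}(i).
\end{proof}

\subsection{Proof of Theorem~\ref{theo-inner}}

Let $Z_t(r)=|\B_r\setminus A_t|$, and define
\[
m=m_I(n)=\sup\{h:\ E[Z_n(n-h)]\ge1\},\qquad
\vartheta=\frac{3\log\log n}{\lambda}.
\]
Note that $w\vartheta\to0$.

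\step{Step 1: the centering.}
For $|s|\le1$ we have
\begin{equation}\label{rough-mean}
E\big[Z_t(t-h_n-\beta_d-s)\big]=\exp\big(-\lambda s+O(K^{2/3})\big).
\end{equation}
For the upper bound, we sum Proposition~\ref{prop-hole} over shells of width
one, and use \eqref{apriori} for depths larger than $K$. For the lower bound,
we keep the outermost shell of width $1/K$, which contains at least
$cn^{d-1}/K$ sites by Lemma~\ref{lem-lattice}. It follows that
$m=h_n+\beta_d+O(K^{-1/3})$, which is \eqref{centering}.

\step{Step 2: the mean number of holes.}
We show that, uniformly for $|t-n|\le\vartheta$ and $|t-r-m|\le2\vartheta$,
\begin{equation}\label{mean}
E[Z_t(r)]=(1+o(1))\,e^{-\lambda(t-r-m)} .
\end{equation}
The right-hand side lies between two powers of $\log n$. By
\eqref{rough-mean}, the sites of depth larger than $m+1/2$ contribute at most
$e^{-cK}$, and we discard them. Partition $\Z^d$ into cubes $Q$ of side
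$\lfloor\eta n\rfloor$. In each cube which meets
$\B_{n+K}\setminus\B_{n-K}$, choose a site $y_Q$ and set
$\pi_Q=P(y_Q\notin A_{\|y_Q\|+m})$.

Let $y\in Q$ have depth $h\in[m-2\vartheta,m+1/2]$ at time $t$.
Proposition~\ref{prop-move}, used in both directions, gives
\[
P\big(y\notin A_{\|y\|+m+1/\log n}\big)-n^{-10d}\le\pi_Q
\le P\big(y\notin A_{\|y\|+m-1/\log n}\big)+n^{-10d}.
\]
In particular $\pi_Q=n^{1-d+o(1)}$. We integrate \eqref{hazard}, and use
$\lambda/\log n\to0$, to get
\[
P(y\notin A_t)=(1+o(1))\,\pi_Q\exp\big(-\lambda(h-m)+O(w|h-m|)\big).
\]
The two functions $\exp(-\lambda(h-m)\pm Cw|h-m|)$ are decreasing in $h$, and
their integrals over $[t-r,m+1/2]$ are both
$(1+o(1))e^{-\lambda(t-r-m)}/\lambda$. By Lemma~\ref{lem-lattice} and summation
by parts, the contribution of $Q$ to $E[Z_t(r)]$ is
\[
(1+o(1))\,\frac{\pi_Q\,\sigma(Q)}{\lambda}\,e^{-\lambda(t-r-m)}+O(n^{-1/4}).
\]
Cubes with $\sigma(Q)\le n^{d-5/4}$ contribute $O(n^{-1/5})$ and are discarded,
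while every other cube does contain such a site $y$. There are $O(\eta^{-d})$
cubes. Summing over them, we get \eqref{mean} with an extra factor
$\sum_Q\pi_Q\sigma(Q)/\lambda$, which depends on $n$ only. By the definition of
$m$, we have for every $x>0$
\[
E[Z_n(n-m-x/\lambda)]\le1\le E[Z_n(n-m+x/\lambda)].
\]
So the extra factor tends to one.

\step{Step 3: concentration at an earlier time.}
Fix $x_1<\dots<x_k$, and let $r_i=n-m-x_i/\lambda$ and $t_0=n-\vartheta$. By
\eqref{mean}, $Z=Z_{t_0}(r_i)$ has mean $(1+o(1))e^{-x_i}\log^3n$. We apply
Corollary~\ref{cor-variance} with $D=\B_{2n}$,
$\Gamma=\B_{r_i}\setminus\{0\}$ and $T=K^3$. With overwhelming probability,
$F=|\Gamma|-Z$, and $Y\le CKZ$ by Lemma~\ref{lem-rate}(i). Thus
\[
\var(Z)\le CK^4E[Z]+CK^{-1}E[Z^2]+o(1).
\]
Since $K^4$ is of order $\log^2n$, we obtain $\var(Z)=o(E[Z]^2)$. Hence
\begin{equation}\label{lln}
\frac{Z_{t_0}(r_i)}{\log^3n}\longrightarrow e^{-x_i}\quad\text{in probability.}
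\end{equation}

\step{Step 4: filling the last holes.}
By \eqref{rough-mean} and \eqref{pair}, with probability tending to one, all
sites of $\B_{r_1}\setminus A_{t_0}$ are isolated and have depth at most
$m+1/2$. We condition on such a cluster $A_{t_0}$, and run the process until
$t_1=n+n^{-1/4}$. As long as the cluster is regular, Lemma~\ref{lem-rate}(i)
says that each of these sites which is still vacant is filled at a rate in
$[\lambda-Cw,\lambda+Cw]$. No two are filled at the same time. We can
therefore realize the fillings with independent Poisson clocks, two for each
site. The first has rate $\lambda-Cw$ and always fills the site. The second has
rate $2Cw$ and fills it with a probability depending on the current cluster.

By Proposition~\ref{prop-regular}, up to an event of vanishing probability, the
set of survivors at time $t_1$ lies between two independent thinnings of
$\B_{r_1}\setminus A_{t_0}$. Both retention probabilities are
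\[
\exp\big(-(\lambda+O(w))(t_1-t_0)\big)=(1+o(1))\log^{-3}n .
\]
With \eqref{lln}, we conclude that $(Z_{t_1}(r_i))_{i\le k}$ converges in law
to the numbers of points in the half-lines $(x_i,\infty)$ of a Poisson process
of intensity $e^{-x}dx$.

Finally, $Z_{n-n^{-1/4}}(r_i)-Z_{t_1}(r_i)$ is a nonnegative integer, and its
mean tends to zero by \eqref{mean}. By \eqref{depoisson}, the same convergence
holds for $|\B_{r_i}\setminus A(|\B_n|)|$. This number is zero exactly when
$\lambda(\delta_I(n)-m)\le x_i$, which gives \eqref{gumbel}.\qed

\section{The outer ball}\label{sec-outer}

We define the centering through a first moment, as before:
\[
\Lambda(t,r)=E\big[|A_t\setminus\B_r|\big],\qquad
m=m_O(n)=\max\{h:\ \Lambda(n,n+h)\ge1\}.
\]

\subsection{The probability of a tentacle}

The first lemma builds a tentacle one site at a time, as in~\cite{AG3}.

\begin{lemma}\label{lem-order}
There is $c_0>0$ such that $c_0K\le m\le K$.
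\end{lemma}

\begin{proof}
The upper bound follows from \eqref{apriori}. Let
$n+c_0K\le\|x\|\le n+c_0K+1$, and assume that $A_{n-1}$ is $(n-1)$-regular.
By Lemma~\ref{lem-rate}(ii), there is a site $b$ with
$G_{A_{n-1}}(0,b)\ge n^{1-d}$, which is joined to $x$ by a path of at most
$j=\lceil2dc_0K\rceil$ steps. After time $n-1$, the first vacant site of this
path is always filled at rate at least $c(2d)^{-j}$. So $P(x\in A_n)$ is at
least half the probability that a Poisson variable of mean $c(2d)^{-j}$ equals
$j$. This is at least $\exp(-Cj^2)$, which exceeds $1/n$ when $c_0$ is small.
There are at least $cn^{d-1}$ such sites $x$, and hence
$\Lambda(n,n+c_0K)\ge1$.
\end{proof}

\begin{proposition}\label{prop-growth}
Let $|t-n|\le1$ and $c_0K/2\le\|x\|-t\le2K$. For $0\le s\le1$,
\[
P(x\in A_{t+s})\ge\frac12\exp\big(csK^{0.01}\big)P(x\in A_t)-n^{-10d}.
\]
\end{proposition}

\begin{proof}
Let $k=\lfloor c_0K/4\rfloor$ and $\Sigma=\B(x,k)$.

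\step{Step 1: stopping explorers near $x$.}
Stop the explorers which reach $\Sigma$. Let $A^\circ_u$ be the resulting
cluster at time $u$, and let $\omega_u$ be the restriction of
$\omega_{A^\circ_u}$ to $\Sigma$. The measure $\omega_u$ increases with $u$.
Stopped explorers do not affect $A^\circ$. So, given the whole process
$A^\circ$, the positions of those stopped up to time $t$ form a Poisson process
on $\Sigma$ of intensity
\[
\nu_t=\int_0^t\rho_u\,\omega_u\,du .
\]
Let $\Phi(A,\nu)$ be the probability that $x$ gets occupied when a Poisson
process of explorers of intensity $\nu$ is released on the cluster $A$. By the
abelian property, $\Phi$ increases in both arguments, and
\begin{equation}\label{cox}
P(x\in A_t)=E\big[\Phi(A^\circ_t,\nu_t)\big],\qquad
P(x\in A_{t+s})\ge E\big[\Phi(A^\circ_t,\nu_{t+s})\big].
\end{equation}
A connected cluster which contains $0$ and $x$ has at least $k$ sites in
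$\Sigma$, and each requires a released explorer. Comparing the two Poisson
laws, we get for $\theta>0$
\begin{equation}\label{tilt}
\Phi\big(A^\circ_t,(1+\theta)\nu_t\big)
\ge(1+\theta)^ke^{-\theta\nu_t(\Sigma)}\,\Phi(A^\circ_t,\nu_t).
\end{equation}

\step{Step 2: the intensity is recent.}
We work on the overwhelming event that $A^\circ_u$ is $u$-regular for all
$u\in[n/4,t]$. Let $r$ be given by Lemma~\ref{lem-rate}(ii) for $A^\circ_t$
and $x$. Decomposing according to the last visit to $\B_r$, we have for
$z\in\Sigma$ and $u\le t$
\[
\omega_u(z)=\sum_{b\in\B_r\setminus\B_{r-1}}G_{A^\circ_u}(0,b)\,k_u(b,z).
\]
Here $k_u(b,z)$ is the probability, starting from $b$, to leave $A^\circ_u$ at
$z$ without returning to $\B_r$. It increases with $u$. By the confinement
estimate, the terms with $\|b-x\|>L/2$ add up to $O(n^{-200d})$. For the other
terms, (R3) at time $t-5w$ and the choice of $r$ give
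\[
G_{A^\circ_{t-5w}}(0,b)\le\exp(-K^{0.009})\,G_{A^\circ_t}(0,b).
\]
Thus $\omega_{t-5w}\le K^{-1}\omega_t+O(n^{-200d})$. Also, $\omega_u=0$ for
$u\le t-2K$ by (R1). Therefore
\[
\nu_t\le\rho_t\big(5w\,\omega_t+2K\omega_{t-5w}\big)
\le6w\rho_t\,\omega_t+O(n^{-100d}).
\]
By (R3) at time $t$, this implies $\nu_t(\Sigma)\le1$. It also implies
\[
\nu_{t+s}\ge\nu_t+s\rho_t\,\omega_t\ge\Big(1+\frac{s}{6w}\Big)\nu_t-O(n^{-100d}).
\]
Adding a measure to $\nu$ increases $\Phi(A,\nu)$ by at most its mass. The
result now follows from \eqref{cox} and \eqref{tilt} with $\theta=s/(6w)$,
since $k/w\ge cK^{0.01}$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo-outer}}

Let $\eps=K^{-0.005}$. We prove that $|\delta_O(n)-m|\le7\eps$ with
probability tending to one. This suffices, as $7\eps\le(\log n)^{-1/500}$ for
large $n$.

\step{Step 1: the first moment has a sharp threshold.}
We claim that, for $m\le h\le m+7\eps$,
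\begin{equation}\label{threshold}
\Lambda(n-\eps,\,n+h-6\eps)\ge\exp(K^{0.004})\,\Lambda(n+\eps,\,n+h)-o(1).
\end{equation}
Let $x$ maximize $P(x\in A_{n+\eps})$ over the sites with
$n+h\le\|x\|\le n+K+2$. By \eqref{apriori},
\[
\Lambda(n+\eps,n+h)\le CKn^{d-1}P(x\in A_{n+\eps})+O(n^{-10d}).
\]
By Lemma~\ref{lem-lattice}, the cube of side $\eta n$ centered at $x$ contains
at least $c\eps(\eta n)^{d-1}$ sites $x'$ with
$n+h-6\eps\le\|x'\|<n+h-5\eps$. For each of them,
Propositions~\ref{prop-move} and~\ref{prop-growth} give
\[
P(x'\in A_{n-\eps})\ge P(x\in A_{n+2\eps})-n^{-10d}
\ge\frac12\exp\big(cK^{0.005}\big)P(x\in A_{n+\eps})-2n^{-10d}.
\]
We sum over $x'$. Since $\eps$ and $\eta$ are comparable to powers of $K$, we
obtain \eqref{threshold}.

\step{Step 2: the upper bound.}
Take $h=m+7\eps$ in \eqref{threshold}. The left-hand side is less than one by
the definition of $m$. Hence $\Lambda(n+\eps,n+m+7\eps)\to0$. By Markov's
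inequality and \eqref{depoisson}, $P(\delta_O(n)\ge m+7\eps)\to0$.

\step{Step 3: the lower bound.}
Let $r=n+m-6\eps$. Kill the explorers outside $\B_r$, and let $F_t$ be the
number killed up to time $t$. Releasing them shows that
$|A_t\setminus\B_r|\le F_t$, and that $A_t\not\subset\B_r$ when $F_t\ge1$. By
\eqref{threshold} with $h=m$,
\[
E[F_{n-\eps}]\ge\tfrac12\exp(K^{0.004}).
\]
Let $M(t)=E[F_t^2]$ and $\delta=\log^{-2}n$. The function $M$ is increasing,
and $M(n)\le Cn^{2d}$. Starting from $n-\eps$, it can double on at most
$C\log n$ consecutive intervals of length $\delta$. So there is
$t\in[n-\eps,n-\eps/2]$ with $M(t+\delta)\le2M(t)$.

We apply Corollary~\ref{cor-variance} at this time $t$, with $D=\B_r$,
$\Gamma=\partial\B_r$ and $T=\log^5n$. Here $Y$ is the rate at which explorers
are killed at time $t$, and this rate increases with time. Given the past at
time $t$, $F_{t+\delta}$ thus dominates a Poisson variable of mean $\delta Y$.
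Therefore $\delta^2E[Y^2]\le M(t+\delta)\le2M(t)$, and \eqref{variance2} gives
\[
\var(F_t)\le C\log^7\!n\,\sqrt{M(t)}+C\,\frac{M(t)}{\log n}+o(1)=o(M(t)).
\]
Hence $P(F_t=0)\le\var(F_t)/M(t)\to0$. By \eqref{depoisson},
$P(\delta_O(n)\ge m-6\eps)\to1$.\qed

\appendix

\section{A lower bound on the probability of a hole}

We keep the notation of the proof of Proposition~\ref{prop-hole}. In
particular, $I$ is defined by \eqref{def-I}.

\begin{proposition}\label{prop-lower}
If $|t-n|\le1$ and $y$ has depth $h\in[h_n/2,2h_n]$ at time $t$, then
\[
P(y\notin A_t)\ge\exp\big(-I-CK^{2/3}\big).
\]
\end{proposition}

\begin{proof}
The bound \eqref{vacant} neglects two things: the sites of $\B_t$ which stay
vacant, and the explorers which leave $\B_t$ and come back. We force the
explorers to avoid $y$, and show that both effects are small on average.

Write $D=\B_t$, $D'=\B_{t+K}$ and $\chi=1-\varphi$. Let $\ell(x)=\ell_t(x)$ in
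$D$, and $\ell(x)=1$ outside. Since $e^{-I}\ge n^{-4d}$, \eqref{apriori} allows
us to replace $A_t$ by $A^{D'}_t$. By \eqref{green-ball} and a last exit
decomposition,
\begin{equation}\label{flux}
\max_{\partial D}\Pi\varphi\le CK^{-2},\qquad
\sum_{x\in\partial D}\Pi\varphi(x)=\frac1{G_t(y,y)}\le1 .
\end{equation}

\step{Step 1: change of measure.}
Under a new law $\tilde P$, we launch a Poisson number of explorers of mean
$N_t\chi(0)$. They jump from $x$ to a neighbor $x'$ with probability
$\chi(x')/(2d\,\Pi\chi(x))$, and are killed outside $D'$. They never visit
$y$. Let $\pi(x)$ be the $\tilde P$-probability that $x$ is occupied, and let
$U(x)$ be the total number of jumps made from $x$. Define
\[
v=\frac{\tilde E[U]}{\Pi\chi}\quad\text{on }D'\setminus\{y\},
\qquad v=0\quad\text{elsewhere}.
\]
Note that $v$ is of the order of $\tilde E[U]$. In $D'\setminus\{y\}$, we have
$\Pi\chi=\chi$ except on $\partial D$. The likelihood ratio thus telescopes
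along each path, and
\[
\frac{d\tilde P}{dP}=e^{N_t\varphi(0)}\prod_{x\text{ occupied}}\chi(x)
\prod_{x\in\partial D}\big(\Pi\chi(x)\big)^{-U(x)} .
\]
By Jensen's inequality and \eqref{flux},
\begin{equation}\label{entropy}
-\log P\big(y\notin A_t^{D'}\big)\le\tilde E\Big[\log\frac{d\tilde P}{dP}\Big]
\le I+C\sum_{x\in D\setminus\{y\}}(1-\pi(x))\varphi(x)+C\max_{\partial D}v .
\end{equation}
Each arrival at $x$ is followed by a jump, unless the explorer settles. In
mean, this reads $\chi\,\Pi v+N_t\chi(0)\id_0=v\,\Pi\chi+\pi$, that is,
\begin{equation}\label{balance}
\Delta v=\frac\pi\chi-N_t\id_0\ \text{ in }D\setminus\{y\},\qquad
\Delta v+v\,\Pi\varphi=\pi\ \text{ in }D'\setminus D .
\end{equation}

\step{Step 2: a site with many expected visits is likely to be occupied.}
We first bound the Green's function $\tilde G$ of the tilted chain. Let
$W=(1/\Pi\chi-1)\id_{\partial D}\le C\id_{\partial D}\Pi\varphi$. The tilted
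jump probability is $(1+W(x))\chi(x')/(2d\chi(x))$, and $1/g\le\chi\le1$
outside $y$. With $\Pi$ restricted to $D'$, and $W$ acting by multiplication,
\[
\tilde G\le g\sum_{j\ge0}\big((1+W)\Pi\big)^j
=g\sum_{j\ge0}\big(G_{D'}W\Pi\big)^jG_{D'} .
\]
By \eqref{green-sums} and \eqref{flux}, the function
$H=\sum_{z}W(z)G_{D'}(\cdot,z)$ satisfies $H\le C/K$ and $\sum H^2\le CK$.
Hence $\tilde G(z,x)\le gG_{D'}(z,x)+CH(z)$. In particular,
\[
\tilde G\le C,\qquad\sum_z\tilde G(z,x)^2\le C(\ell(x)+K).
\]
We apply Proposition~\ref{prop-variance} to the tilted chain, with weight one
on the edges leaving $x$ and zero elsewhere. Then $F=U(x)$,
$\E_0[X_A^2]\le2\tilde G(x,x)\E_0[X_A]$, and $\psi_A(z)\le\tilde G(z,x)$. The
mean number of explorers which settle at a given site is at most one. So the
variance of $U(x)$ is at most $C(v(x)+\ell(x)+K)$. A site with $U(x)\ge1$ is
occupied, and Chebyshev's inequality gives
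\begin{equation}\label{chebyshev}
1-\pi(x)\le C\,\frac{v(x)+\ell(x)+K}{v(x)^2},\qquad x\in D'\setminus\{y\}.
\end{equation}

\step{Step 3: the vacant sites.}
Let $f=G_t(N_t\id_0-\chi^{-1}\id_{D\setminus\{y\}})$. By \eqref{balance},
$v-f+f(y)\varphi$ is superharmonic in $D\setminus\{y\}$. It is nonnegative at
$y$ and outside $D$, hence everywhere. Now $\chi^{-1}=1+\varphi/\chi$, so that
$f(y)\le dh^2+C$. Also, by \eqref{green-sums} and the Cauchy--Schwarz
inequality, $f(x)\ge\mu_t(x)-C\sqrt{K\ell(x)}$. Thus, for
$x\in D\setminus\{y\}$,
\[
v(x)\ge\mu_t(x)-dh^2\varphi(x)-C\sqrt{K\ell(x)} .
\]
We claim that $\mu_t(x)-dh^2\varphi(x)\ge c\,\ell(x)^2-C\ell(x)$. Recall
\eqref{u} and \eqref{mu}, and let $R$ be a large constant.
\begin{itemize}
\item If $\ell(x)<h/2$, then $h^2\varphi(x)\le C\ell(x)$ by \eqref{green-ball}.
\item If $\ell(x)\ge h/2$ and $\|x-y\|\ge R$, then
$h^2\varphi(x)\le C\ell(x)^2/R$.
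\item If $\|x-y\|<R$, then $\mu_t(x)=(1+o(1))dh^2$ and $\varphi(x)\le1-1/g$.
\end{itemize}
The claim follows in each case. Set $b=C_1K^{1/3}$ with $C_1$ large. Then
$v(x)\ge c\,\ell(x)^2$ whenever $\ell(x)\ge b$ and $x\ne y$. By
\eqref{chebyshev}, if $x\in D'\setminus\{y\}$ satisfies $\ell(x)\ge b$ or
$v(x)\ge b^2$, then
\begin{equation}\label{loss}
1-\pi(x)\le\epsilon(x):=C\Big(\frac{K}{(b+\ell(x))^4}+\frac1{(b+\ell(x))^2}\Big)
\le CK^{-1/3}.
\end{equation}
Summing over shells with \eqref{green-sums}, we obtain
\begin{equation}\label{error1}
\sum_{x\in D\setminus\{y\}}(1-\pi(x))\varphi(x)
\le Cb^2+C\sum_{j\ge b}(j\wedge K)\Big(\frac K{j^4}+\frac1{j^2}\Big)\le CK^{2/3}.
\end{equation}

\step{Step 4: the returning explorers.}
We bound $v$ on $\partial D$ with a supersolution. Let $s=t+M$, with $M\ge2$ a
large constant, and set
\[
V_0=G_s\big(N_t\id_0-1+2\epsilon+\id_{\partial D}\big)
=\mu_s-(N_s-N_t)G_s(0,\cdot)+G_s\big(2\epsilon+\id_{\partial D}\big)
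\]
in $\B_s$, and $V_0=0$ outside. The maxima of $\epsilon$ on the shells of width
one of $\B_s$ add up to at most $C(1+MK^{-1/3})$. By \eqref{green-sums}, the
last term of $V_0$ is thus at most $C\ell_s$ for large $n$, with $C$
independent of $M$. On $\B_s\setminus\B_{s-1}$ this gives $V_0\le C-cM$. We fix
$M$ so that this is negative, and then $\Delta V_0\le0$ outside $\B_s$.

The same bounds give $V_0\le C$ on $\partial D$. Moreover, $V_0-u_t$ is
superharmonic in $\B_s$ and is $O(1)$ on $\partial\B_s$. By \eqref{u}, there is
a constant $C_2$ with $V_0\ge-C_2$ everywhere. Let
\[
V=V_0+C_2+b^2\ge b^2,\qquad
\mathcal L=\Delta+\id_{\partial D}\,\Pi\varphi ,
\]
where the second term of $\mathcal L$ acts by multiplication. By \eqref{flux},
$V\,\Pi\varphi\le1$ on $\partial D$. Hence
$\mathcal LV\le1-2\epsilon-N_t\id_0$ in $\B_s$, and $\mathcal LV\le0$ outside.
On the other hand, by \eqref{balance} and \eqref{loss},
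\begin{equation}\label{strict}
\mathcal Lv\ge1-\epsilon-N_t\id_0>\mathcal LV
\qquad\text{at each site of $D'\setminus\{y\}$ where }v\ge b^2 .
\end{equation}
Finally, $\mathcal L\chi=0$ in $D'\setminus\{y\}$.

Suppose that $(v-V)/\chi$ has a positive maximum $\theta$ over
$D'\setminus\{y\}$, attained at $x$. The function $v-V-\theta\chi$ is then
nonpositive on $\Z^d$ and vanishes at $x$, so that
$\mathcal L(v-V-\theta\chi)(x)\le0$. Since $v(x)>V(x)\ge b^2$, this contradicts
\eqref{strict}. Hence $v\le V$, and $\max_{\partial D}v\le b^2+C\le CK^{2/3}$.
We insert this bound and \eqref{error1} in \eqref{entropy} to conclude.
\end{proof}

\end{document}
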